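\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\spr}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}

\begin{document}

\title[Sharp bounds for peakon resolution]{An interaction estimate for truncated spectral problems and sharp bounds for peakon resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Camassa--Holm equation, long-time asymptotics, interaction estimate}
\subjclass[2020]{Primary 37K40, 35Q35; Secondary 35B40, 34L15}

\begin{abstract}
We measure the distance, uniformly on the whole line, between a conservative solution of the dispersionless Camassa--Holm equation and the trains of separated peakons whose heights are prescribed by its spectrum. For all initial data in $H^1(\R)$, the time integral of the fifth power of this distance is at most an absolute constant times the square of the energy. If the initial momentum is a finite signed measure, then the third power is controlled by the total variation in the same way. Both exponents are optimal. The proof rests on a monotonicity property of the eigenvalues of a truncated isospectral problem.
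\end{abstract}

\maketitle

\section{Introduction}

Decaying solutions of an integrable wave equation are expected to break up into solitons and radiation. A theorem to this effect describes the final state, but it need not say how much time a solution can spend away from a state of this kind. We are going to answer this question for the dispersionless Camassa--Holm equation \cite{ch},
\begin{align}\label{eqnCH}
 u_t+uu_x+P_x=0, \qquad P=\frac12\,\E^{-|\,\cdot\,|}\ast\Bigl(u^2+\frac12u_x^2\Bigr),
\end{align}
whose solitons are the peakons $c\,\E^{-|x-ct|}$ and whose isospectral problem is
\begin{align}\label{eqnISO}
 -f''+\frac14f=z\,\omega f, \qquad \omega=u-u_{xx}.
\end{align}

McKean \cite{mckean} conjectured that each eigenvalue $\lambda$ in the spectrum $\sigma$ of \eqref{eqnISO} gives rise to one peakon and that nothing else remains. This was known for multi-peakons \cite{bss}, was then shown for a class of low-regularity solutions \cite{li}, and was proved by Eckhardt and Teschl \cite{et13} when $\omega$ is a finite signed measure. By means of a coupling problem for entire functions, they later showed \cite[Theorem~4.1]{et16} that
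\begin{align}\label{eqnET}
 u(x,t)=\sum_{\lambda\in\sigma}\frac{1}{2\lambda}\E^{-\left|x-\frac{t}{2\lambda}+\xi_\lambda\right|}+o(1), \qquad t\to\infty,
\end{align}
with explicit phase shifts $\xi_\lambda$, uniformly in closed sectors containing only finitely many of the rays $2\lambda x=t$. The coupling problem has since been shown to be uniquely solvable \cite{ec19}, and the method extends to conservative solutions with decaying data \cite{ec17}, \cite{ekt}. Related results include the asymptotic stability of peakons for nonnegative momentum \cite{mo18}, local decay by virial estimates \cite{ackm} and the long-time behavior of infinite-peakon solutions \cite{cek}.

The error term in \eqref{eqnET} comes from a compactness argument and has no rate. Some care is needed in asking for one. Since solutions can be translated in time, no bound in terms of conserved quantities can decay pointwise in $t$. Nor can such a bound refer to the fixed lines in \eqref{eqnET}, because a peakon only acquires its last phase shift in an interaction which may be postponed indefinitely. What one may hope to control is the total amount of time during which the solution is not close to a train of peakons with the correct heights and free positions.

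We determine the optimal bound of this type. Let $R(t)$ denote the distance, in the supremum norm on $\R$, between $u(\,\cdot\,,t)$ and the trains of separated peakons with heights $1/(2\lambda)$; see Definition~\ref{defRes}. Theorem~\ref{thmMain} states that every conservative solution with initial data $u_0\in H^1(\R)$ satisfies
\begin{align}\label{eqnIntro}
 \int_\R R(t)^{2p+1}dt\leq C\biggl(\sum_{\lambda\in\sigma}\frac{1}{|2\lambda|^p}\biggr)^2, \qquad 1\leq p\leq2,
\end{align}
with an absolute constant $C$. Thus $R(t)>\varepsilon$ holds for a total time of at most $C\|u_0\|_{H^1}^4\varepsilon^{-5}$. If the initial momentum $\omega_0$ is a finite measure, as in \cite{et16}, this time is at most $C|\omega_0|(\R)^2\varepsilon^{-3}$. Both bounds are attained up to a constant factor. No sign, decay or spectral gap condition is imposed, and wave breaking is allowed. As a by-product, the restriction to sectors in \eqref{eqnET} can be dropped. We are not aware of an earlier bound for peakon resolution which depends only on a norm of the data. In this generality, however, we do not obtain a formula for the positions of the peakons.

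Our main tool is the spectral problem obtained by cutting off the solution at a point $x$. We will see that any two of its eigenvalues, viewed as functions of $x$ and $t$, have a Jacobian of fixed sign. This yields a bounded monotone functional for each pair of eigenvalues. The use of such functionals is in the spirit of Glimm's interaction potential \cite{gl}, of interaction Morawetz estimates \cite{ckstt}, \cite{pv} and of Moser's treatment of the finite Toda lattice \cite{mos}. The idea of measuring closeness to a peakon by $u-u_x$ on its left and $u+u_x$ on its right is due to Constantin and Strauss \cite{cs}.

All solutions and test functions are real-valued. We write $A\lesssim B$ if $A\leq CB$ with an absolute constant $C$, and we set $\Z^\ast=\Z\backslash\{0\}$.

\section{Trains of peakons}

We begin by making precise what it means for a function to be close to a train of peakons. Let $c=(c_n)_{n\in\Z^\ast}$ be a real sequence which tends to zero and let $\varepsilon>0$.

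\begin{definition}\label{defRes}
A bounded function $u$ on $\R$ is $\varepsilon$-resolved with heights $c$ if there are a finite set $J\subset\Z^\ast$ and points $x_n$, $n\in J$, with the following properties:
\begin{enumerate}
\item[{\em (C)}] Completeness: One has $|c_n|\leq\varepsilon$ for all $n\notin J$.
\item[{\em (S)}] Separation: The open intervals $B_n$, $n\in J$, with center $x_n$ and radius $\frac12+\ln_+(|c_n|/\varepsilon)$ are disjoint.
\item[{\em (A)}] Approximation:
\begin{align*}
 \biggl|u(x)-\sum_{n\in J}c_n\E^{-|x-x_n|}\biggr|\leq\varepsilon, \quad x\in\R.
\end{align*}
\end{enumerate}
The infimum of all such $\varepsilon$ is denoted by $R(u,c)$.
\end{definition}

All three conditions persist when $\varepsilon$ is increased.

\begin{lemma}\label{lemR}
If $u$ is $\varepsilon$-resolved with heights $c$, then
\begin{align}\label{eqnTails}
 \sum_{n\in J:\,x\notin B_n}|c_n|\E^{-|x-x_n|}\leq2\varepsilon, \quad x\in\R.
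\end{align}
In particular, $|u-c_n\E^{-|\,\cdot\,-x_n|}|\leq3\varepsilon$ on $B_n$ and $|u|\leq3\varepsilon$ outside of these intervals. Moreover, one always has
\begin{align}\label{eqnLip}
 |R(u,c)-R(\tilde u,\tilde c)|\leq\|u-\tilde u\|_\infty+4\|c-\tilde c\|_\infty.
\end{align}
\end{lemma}

\begin{proof}
Each term in \eqref{eqnTails} is at most $\varepsilon\,\E^{-1/2-\mathrm{dist}(x,B_n)}$. As the intervals are disjoint and have length at least one, the sum is at most $\varepsilon/\sinh(1/2)\leq2\varepsilon$. Next, let $\eta$ be the right-hand side of \eqref{eqnLip}. Replacing $(c,\varepsilon)$ by $(\tilde c,\varepsilon+\eta)$ does not enlarge the intervals $B_n$, and $\sum_{n\in J}\E^{-|x-x_n|}\leq4$. Hence the same points show that $\tilde u$ is $(\varepsilon+\eta)$-resolved with heights $\tilde c$.
\end{proof}

The relevant heights come from \eqref{eqnISO}. Let $\cH$ be the space $H^1(\R)$ with the inner product
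\begin{align*}
 \spr{f}{g}=\int_\R f'g'+\frac14fg\,dx
\end{align*}
and norm $\|\cdot\|$, whereas $\|f\|_{H^1}^2=\int f^2+f'^2$. The unit vector $k_x(y)=\E^{-|x-y|/2}$ satisfies $\spr{f}{k_x}=f(x)$. For $u\in H^1(\R)$ we define a self-adjoint operator $K_u$ on $\cH$ by
\begin{align}\label{eqnK}
 \spr{K_uf}{g}=\frac12\int_\R ufg+u'(fg)'\,dx,
\end{align}
so that $\|K_u\|\lesssim\|u\|_{H^1}$. Its nonzero eigenvalues are the numbers $1/(2\lambda)$, $\lambda\in\sigma$.

For a multi-peakon profile $u=\sum_im_i\E^{-|\,\cdot\,-q_i|}$ one has
\begin{align}\label{eqnKMP}
 K_u=\sum_im_i\spr{\,\cdot\,}{k_{q_i}}k_{q_i}, \qquad \mathrm{tr}\,K_u^2=\sum_{i,j}m_im_j\E^{-|q_i-q_j|}=\frac12\|u\|_{H^1}^2.
\end{align}
These profiles are dense in $H^1(\R)$, and so $K_u$ is always a Hilbert--Schmidt operator. We list its positive eigenvalues as $c_1\geq c_2\geq\cdots$ and its negative ones as $c_{-1}\leq c_{-2}\leq\cdots$, fill up finite lists with zeros, and call the resulting sequence $c(u)$. It satisfies
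\begin{align}\label{eqnTrace}
 \sum_nc_n^2=\frac12\|u\|_{H^1}^2, \qquad \sum_n|c_n|\leq\frac12|\omega|(\R),
\end{align}
the latter provided that $\omega$ is a finite measure. Indeed, for orthonormal eigenfunctions $f_n$ we then have $2c_n=\int f_n^2\,d\omega$, and $\sum_nf_n(x)^2\leq1$ by Bessel's inequality.

Finally, we set $v_\pm=u\pm u'$ and record the identities
\begin{align}\label{eqnIds}
 uF+u'F'=\mp(uF)'+v_\pm(F\pm F'), \qquad f'^2+\frac{f^2}{4}=\mp\frac{(f^2)'}{2}+\Bigl(\frac f2\pm f'\Bigr)^2.
\end{align}

\section{A local criterion}

In this section, we fix $u\in H^1(\R)$ and bound $R(u,c(u))$ by a local quantity. For a single peakon, $v_-$ vanishes to the left of the peak and $v_+$ vanishes to the right of it. This suggests introducing
\begin{align*}
 a_-(x)=\|v_-\|_{L^2(x-1,x)}, \quad a_+(x)=\|v_+\|_{L^2(x,x+1)}, \quad s(x)=\|u\|_{H^1(x-1,x+1)},
\end{align*}
as well as the {\em defect}
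\begin{align}
 \rho=\frac{\bigl(a_-^2a_+^2(a_-^2+a_+^2)\bigr)^{1/3}}{s},
\end{align}
which is set to zero where $s$ vanishes. Since $a_-^2+a_+^2\leq2s^2$, we have $\rho\leq2s$.

\begin{theorem}\label{thmLocal}
For every $u\in H^1(\R)$ one has $R(u,c(u))\lesssim\|\rho\|_\infty$.
\end{theorem}

Both sides are homogeneous of degree one in $u$. We may therefore assume $\rho\leq1$ for the rest of this section and have to show that $R(u,c(u))\lesssim1$. The formula
\begin{align}\label{eqnVoC}
 u(y)=u(x)\E^{y-x}+\int_y^x\E^{y-r}v_-(r)\,dr, \quad y\leq x,
\end{align}
and its mirror image give $s\lesssim a_-+a_++|u|$. With $\theta=\min(a_-,a_+)$ and $\Theta=\max(a_-,a_+)$, our assumption thus implies $\theta^2\Theta^4\lesssim\Theta^3+|u|^3$. Distinguishing whether or not $\Theta\geq1$, and then whether or not $\Theta^2\geq|u|$, we obtain
\begin{align}\label{eqnTheta}
 \theta^2\lesssim1+\frac{|u|^3}{\Theta^4}, \qquad \theta^2\leq C_0(1+|u|),
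\end{align}
with an absolute constant $C_0\geq1$. Consequently, the line is covered by the closed sets
\begin{align*}
 S_\pm=\bigl\{x\in\R\,|\,a_\pm(x)^2\leq C_0(1+|u(x)|)\bigr\}.
\end{align*}

\begin{lemma}\label{lemTent}
There is an absolute constant $\Lambda\geq1$ such that the following holds whenever $x\in S_-$, $|u(x)|\geq3\Lambda$ and $L=\ln(|u(x)|/\Lambda)$:
\begin{enumerate}
\item[{\em (i)}] $|u(y)-u(x)\E^{y-x}|\leq\Lambda$ for $y\in[x-L,x]$.
\item[{\em (ii)}] $\int_{x-1}^x(x-y)v_-(y)^2dy\leq\Lambda$, and $a_-(x-k)\leq\Lambda$ for integers $1\leq k\leq L$.
\item[{\em (iii)}] The interval $[x-L,x-\frac12]$ does not meet $S_+$.
\end{enumerate}
The mirrored statements hold for $x\in S_+$.
\end{lemma}

\begin{proof}
Consider first any $x\in S_-$ with $h=|u(x)|\geq h_0$, where $h_0\geq128C_0$ is a large absolute constant. Then $a_-(x)^2\leq2C_0h$, and \eqref{eqnVoC} gives $h/4\leq|u|\leq2h$ on $[x-1,x]$. Put $\ell_0=64C_0/h\leq1/2$. Since $v_+=2u-v_-$, we have
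\begin{align*}
 a_+(x-\ell)\geq\frac{h\sqrt\ell}{2}-\sqrt{2C_0h}\geq\frac{h\sqrt\ell}{4}, \quad \ell_0\leq\ell\leq1.
\end{align*}
As $h^2\ell/16\geq4C_0h>C_0(1+2h)$, the point $x-\ell$ does not belong to $S_+$. Hence $\Theta=a_+$ at this point, and \eqref{eqnTheta} yields
\begin{align}\label{eqnStep}
 x-\ell\in S_-\backslash S_+, \qquad a_-(x-\ell)^2\lesssim1+\frac{1}{h\ell^2}, \qquad \ell_0\leq\ell\leq1.
\end{align}
Cover $[x-1,x]$ by $[x-\ell_0,x]$ and the intervals $[x-2\ell,x-\ell]$ with $\ell=2^j\ell_0<1$, $j\geq0$. Summing over these $\ell$, we get
\begin{align*}
 \int_{x-1}^x|v_-|\,dy & \lesssim\sqrt{h\ell_0}+\sum_\ell\Bigl(\sqrt\ell+\frac{1}{\sqrt{h\ell}}\Bigr)\lesssim1, \\
 \int_{x-1}^x(x-y)v_-^2\,dy & \lesssim h\ell_0+\sum_\ell\Bigl(\ell+\frac{1}{h\ell}\Bigr)\lesssim1.
\end{align*}
Let $C_1$ be an absolute bound for these two integrals and for $a_-(x-1)$, and put $\Lambda=h_0+3C_1$.

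Now let $x$ be as in the claim. If the above applies at $x,x-1,\ldots,x-k+1$, then $x-k\in S_-$, and \eqref{eqnVoC} gives $|u(y)-u(x)\E^{y-x}|\leq3C_1$ on $[x-k,x]$. For $k\leq L$ it follows that $|u(x-k)|\geq h_0$, so that the above applies at $x-k$ too. This proves (i) and (ii) by induction and shows that $|u|\geq h_0$ on $[x-L,x]$. To obtain (iii), apply \eqref{eqnStep} successively at $x,x-\frac12,x-1,\ldots$ within this interval.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLocal}]
We first locate the peakons and then identify their heights.

Call $x$ a {\em peak} if $x\in S_-\cap S_+$ and $|u(x)|\geq3\Lambda$. Choose a maximal family of peaks $x_j$, $j\in J$, with mutual distances at least one. It is finite because $u$ decays. We set
\begin{align*}
 h_j=u(x_j), \qquad L_j=\ln(|h_j|/\Lambda)>1, \qquad T_j=[x_j-L_j,x_j+L_j].
\end{align*}
The index set $J\subset\Z^\ast$ is chosen such that the positive heights are $h_1\geq h_2\geq\cdots$ and the negative ones are $h_{-1}\leq h_{-2}\leq\cdots$. For $n\in\Z^\ast\backslash J$ we put $h_n=0$.

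The intervals $T_j$ are disjoint. Indeed, if $x_i<x_j$, then $[x_i+\frac12,x_i+L_i]$ does not meet $S_-$, whereas $[x_j-L_j,x_j-\frac12]$ is contained in $S_-$. Since $x_i+\frac12\leq x_j-\frac12$, the first interval lies to the left of the second one.

We claim that $|u|\leq5\Lambda$ outside of the intervals $T_j$. Suppose that $|u(x)|>5\Lambda$ and, by symmetry, that $x\in S_-$. Let $x^\ast\geq x$ be maximal such that $[x,x^\ast]\subseteq S_-$ and $|u|\geq3\Lambda$ on $[x,x^\ast]$. By Lemma~\ref{lemTent}~(i) at $x^\ast$, with the corresponding length $L^\ast$, we have $|u(x^\ast-L^\ast)|\leq2\Lambda$. Hence $x>x^\ast-L^\ast$, and the same estimate gives $|u(x^\ast)|\geq4\Lambda\E^{x^\ast-x}$. By maximality, $x^\ast$ is then a limit of points outside of $S_-$. So it belongs to $S_+$ and is a peak. Thus $|x^\ast-x_j|<1$ for some $j$, and
\begin{align*}
 |h_j|\E^{-|x^\ast-x_j|}\geq|u(x^\ast)|-\Lambda\geq3\Lambda\E^{x^\ast-x},
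\end{align*}
which shows that $x\in T_j$.

The terms $|h_j|\E^{-|x-x_j|}$ with $x\notin T_j$ add up to at most $2\Lambda/(1-\E^{-2})\leq3\Lambda$. Together with Lemma~\ref{lemTent}~(i), this shows that $u$ is $8\Lambda$-resolved with heights $(h_n)$. In view of \eqref{eqnLip}, it remains to prove that
\begin{align}\label{eqnMatch}
 |c_n(u)-h_n|\lesssim1, \quad n\in\Z^\ast.
\end{align}

For this purpose we estimate the quadratic form of $K_u$. Let $I$ be an interval of length at most one on which $|u|\leq5\Lambda$, and let $x\in I$ divide $\int_Iu'^2$ into equal parts. Then $\theta(x)\geq\|u'\|_{L^2(I)}/\sqrt2-5\Lambda$, so that $\|u\|_{H^1(I)}\lesssim1$ by \eqref{eqnTheta}. We apply this to the intervals $[k,k+1]\backslash\bigcup_jT_j$, $k\in\Z$, and sum over $k$. It follows that the complement of $\bigcup_jT_j$ contributes $O(\|f\|^2)$ to $\spr{K_uf}{f}$.

Denote the contributions of $T_j$ to $\spr{K_uf}{f}$ and $\|f\|^2$ by $\mathfrak k_j(f)$ and $\|f\|_j^2$. Let $(v,\tilde f)$ stand for $(v_-,f/2-f')$ on the left half of $T_j$ and for $(v_+,f/2+f')$ on the right half. With $f_j=f(x_j)$ and $F_j=\|\tilde f\|_{L^2(T_j)}$, the identities \eqref{eqnIds} give
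\begin{align}
 \mathfrak k_j(f) & =h_jf_j^2-\frac12\sum_\pm(uf^2)(x_j\pm L_j)+\int_{T_j}vf\tilde f\,dy, \notag\\
 \|f\|_j^2 & =f_j^2-\frac12\sum_\pm f(x_j\pm L_j)^2+F_j^2. \label{eqnNormj}
\end{align}
Note that $F_j$ and the maximum of $|f|$ on $T_j$ are $O(\|f\|_j)$. Within distance one of $x_j$ we use $|f(y)|\leq|f_j|+|y-x_j|^{1/2}\|f\|_j$ and $a_\pm(x_j)^2\lesssim|h_j|$. On the rest of $T_j$ we use the Sobolev inequality on unit intervals. Lemma~\ref{lemTent}~(ii) then yields $\|vf\|_{L^2(T_j)}\lesssim|h_j|^{1/2}|f_j|+\|f\|_j$. Since $|u(x_j\pm L_j)|\leq2\Lambda$, we arrive at
\begin{align}\label{eqnForm}
 |\mathfrak k_j(f)-h_jf_j^2|\leq C_2\bigl(|h_j|^{1/2}|f_j|F_j+\|f\|_j^2\bigr)
\end{align}
with an absolute constant $C_2$.

Solving for $f$ in terms of $\tilde f$, one sees that $|f(x_j\pm L_j)|$ is at most $\E^{-L_j/2}|f_j|$ plus the $L^2$ norm of $\tilde f$ on the respective half of $T_j$. Inserting this into \eqref{eqnNormj} and using $(\alpha+\beta)^2\leq3\alpha^2+\frac32\beta^2$, we find
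\begin{align}\label{eqnCoerc}
 f_j^2+\frac14F_j^2\leq\|f\|_j^2+\frac{3\Lambda}{|h_j|}f_j^2.
\end{align}
If $h_j>0$, we bound the mixed term in \eqref{eqnForm} by $h_jF_j^2/4+C_2^2f_j^2$ and apply \eqref{eqnCoerc}. If $h_j<0$, we bound it by $|h_j|f_j^2+C_2^2F_j^2/4$. With an absolute constant $C_3$, this gives
\begin{align*}
 \mathfrak k_j(f)\leq\begin{cases}(h_j+C_3)\|f\|_j^2, & h_j>0,\\ C_3\|f\|_j^2, & h_j<0\text{ or }f_j=0.\end{cases}
\end{align*}
Let $n\geq1$. If $f$ vanishes at all $x_j$ with $j\in J$ and $1\leq j<n$, then $\spr{K_uf}{f}\leq(h_n+O(1))\|f\|^2$. The min-max principle implies $c_n\leq h_n+O(1)$.

For the converse, consider the function which equals
\begin{align*}
 f(y)=\frac{\sinh((L_j-|y-x_j|)/2)}{\sinh(L_j/2)}
\end{align*}
on $T_j$ and vanishes elsewhere. It has $f_j=1$, $F_j^2=2/(\E^{L_j}-1)\lesssim1/|h_j|$ and $\|f\|^2=1+F_j^2$. By \eqref{eqnForm}, its Rayleigh quotient is $h_j+O(1)$. For different $j$ these functions have disjoint supports, so they are orthogonal both in $\cH$ and with respect to the form \eqref{eqnK}. Hence $c_n\geq h_n-O(1)$, which is trivial if $n\notin J$. This proves \eqref{eqnMatch} for $n\geq1$, and replacing $u$ by $-u$ gives the remaining cases.
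\end{proof}

\section{Truncated spectral problems}

We now turn to the time evolution. For every $u_0\in H^1(\R)$, equation \eqref{eqnCH} has a global conservative solution $u$, accompanied by energy measures $\mu(\,\cdot\,,t)$ with $d\mu(\,\cdot\,,0)=(u_0^2+u_0'^2)dx$; see \cite{bc}, \cite{hr}. We will use the following known facts.
\begin{enumerate}
\item[(F1)] The function $u$ is continuous. The measures $\mu(\,\cdot\,,t)$ depend weakly continuously on $t$, have total mass $\|u_0\|_{H^1}^2$ and absolutely continuous part $(u^2+u_x^2)dx$; \cite{bc}, \cite{hr}.
\item[(F2)] If initial data converge in $H^1(\R)$, then the solutions converge uniformly on $\R$ at each fixed time; \cite{hr}.
\item[(F3)] If $u_0$ is a multi-peakon profile, then there is a finite set $\Gamma$ of collision times outside of which
\begin{align}\label{eqnMP}
 u(x,t)=\sum_{i=1}^Nm_i(t)\E^{-|x-q_i(t)|}
\end{align}
with smooth $m_i$ and distinct smooth $q_i$ satisfying $\dot q_i=u(q_i,t)$. For $t\notin\Gamma$, the measure $\mu(\,\cdot\,,t)$ is absolutely continuous and $c(u(\,\cdot\,,t))=c(u_0)$; \cite{hrmp}, \cite[Section~2, Theorem~5.1 and Proposition~5.4]{ek}.
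\end{enumerate}

Throughout this section, $u$ is a multi-peakon solution as in (F3) and $c=c(u_0)$. We write $D=\partial_t+u\,\partial_x$ and
\begin{align*}
 A_\pm(x,t)=\int_{\pm(y-x)>0}\E^{-|x-y|}v_\pm(y,t)^2dy.
\end{align*}
An integration by parts shows that $P\pm P_x=(u^2+A_\pm)/2$. Away from the peaks and collision times, \eqref{eqnCH} gives $Du=-P_x$ and $Du_x=u^2-u_x^2/2-P$, and therefore
\begin{align}\label{eqnEvol}
 Du=\frac{A_--A_+}{4}, \qquad Dv_++u_xv_+=\frac{v_+^2-A_+}{2}, \qquad \partial_xA_+=A_+-v_+^2.
\end{align}

For $t\notin\Gamma$, the {\em truncation} of $u(\,\cdot\,,t)$ at $x$ is the multi-peakon profile which equals $u(y,t)$ for $y\leq x$ and $u(x,t)\E^{x-y}$ for $y\geq x$. Let $K_{x,t}$ be the associated operator, $c_n(x,t)$ its eigenvalues, and $\nu_{x,t}$ its spectral measure with respect to the unit vector $k_x$. We abbreviate $\nu_n=\nu_{x,t}(\{c_n(x,t)\})$.

\begin{lemma}\label{lemFlow}
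The functions $c_n(x,t)$ are continuous on $\R\times(\R\backslash\Gamma)$. Where they do not vanish, they are locally Lipschitz continuous and satisfy
\begin{align}\label{eqnFlow}
 \partial_xc_n(x,t)=\frac{v_+^2\,\nu_n}{4c_n(x,t)}, \qquad Dc_n(x,t)=-\frac{A_+\nu_n}{4}
\end{align}
away from the peaks.
\end{lemma}

\begin{proof}
Let $\phi(z,\cdot\,,t)$ be the solution of \eqref{eqnISO} which equals $\E^{x/2}$ to the left of all peaks, and put $\Phi=\E^{-x/2}\phi$. If $x$ is not one of the $q_i$, then the momentum of the truncation is the restriction of $\omega$ to $(-\infty,x)$ plus $v_+(x,t)\delta_x$. The Wronskian of the two decaying solutions of the truncated problem is thus the polynomial
\begin{align*}
 W(z,x,t)=\E^{-x/2}\Bigl(\phi_x+\frac12\phi-zv_+\phi\Bigr).
\end{align*}
Its zeros are the eigenvalues of this problem and are simple \cite[Section~3]{ek}. Moreover, $(1-2zK_{x,t})^{-1}k_x$ is its Green's function with pole at $x$. This means that
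\begin{align}\label{eqnWG}
 W=\prod_n\bigl(1-2zc_n(x,t)\bigr), \qquad \frac{\Phi}{W}=\int_\R\frac{d\nu_{x,t}(b)}{1-2zb}.
\end{align}
The jumps of $\phi_x$ and $zv_+\phi$ at a peak cancel. Hence $Y=(\Phi,W)^\top$ is continuous, and it is smooth between the curves $x=q_i(t)$ up to the boundary. This gives the asserted regularity.

We claim that away from the peaks and for $z\neq0$ one has $Y_x=UY$ and $DY=VY$, where
\begin{align}\label{eqnLax}
 U=\begin{pmatrix}zv_+-1&1\\-z^2v_+^2&-zv_+\end{pmatrix}, \qquad V=\begin{pmatrix}\frac{1}{2z}-u&-\frac{1}{2z}\\ \frac{z}{2}A_+&0\end{pmatrix}.
\end{align}
The first equation follows from $W=\Phi_x+\Phi-zv_+\Phi$, since $\Phi_{xx}+\Phi_x=0$ and $\partial_xv_+=v_+$ between the peaks. For the second one, we compute
\begin{align*}
 UV-VU=\begin{pmatrix}\frac z2(A_+-v_+^2)&-u_x\\ \frac z2(A_+-v_+^2)+z^2v_+(uv_+-A_+)&-\frac z2(A_+-v_+^2)\end{pmatrix}.
\end{align*}
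By \eqref{eqnEvol}, this matrix equals $V_x-DU-u_xU$. As $\partial_xD=D\partial_x+u_x\partial_x$, the function $Z=DY-VY$ therefore solves $Z_x=UZ$ between the peaks. It is continuous across them, because $D$ is tangent to the curves $x=q_i(t)$. To the left of all peaks we have $Y=(1,1-2zu)^\top$ and $A_-=0$, so that $Z=0$ there by \eqref{eqnEvol}. Thus $Z$ vanishes identically.

Finally, write $W=(1-2zc_n(x,t))W_n$ and evaluate at $z=1/(2c_n(x,t))$. At this point $W_n\neq0$, and \eqref{eqnWG} gives $\Phi=\nu_nW_n$. The second rows of our two systems become
\begin{align*}
 -2z\,\partial_xc_n(x,t)=-z^2v_+^2\nu_n, \qquad -2z\,Dc_n(x,t)=\frac z2A_+\nu_n,
\end{align*}
which is \eqref{eqnFlow}.
\end{proof}

Given a continuous function $w\colon\R\to[0,\infty)$, we set $g(b)=\int_0^br\,w(r)\,dr\geq0$ and define the {\em interaction} at a time $t\notin\Gamma$ by
\begin{align}\label{eqnI}
 \mathcal I(t)=\int_\R v_+^2A_+\biggl(\iint|b-b'|\,w(b)w(b')\,d\nu_{x,t}(b)\,d\nu_{x,t}(b')\biggr)dx.
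\end{align}

\begin{theorem}\label{thmInt}
For every multi-peakon solution and every such weight $w$,
\begin{align}
 \int_\R\mathcal I(t)\,dt\leq16\biggl(\sum_ng(c_n)\biggr)^2.
\end{align}
\end{theorem}

\begin{proof}
If $v_+(x,t)\neq0$, then $k_x$ lies in the range of $K_{x,t}$ by \eqref{eqnKMP}, so that $\nu_{x,t}(\{0\})=0$. By monotone convergence, we may thus assume that $w$ vanishes near zero. The functions $G_n(x,t)=g(c_n(x,t))$ are then locally Lipschitz continuous for $t\notin\Gamma$ and nondecreasing in $x$ by \eqref{eqnFlow}. They equal $g(c_n)$ to the right of all peaks. They vanish for $x$ near $-\infty$, uniformly for bounded $t$, since the truncation is a single peakon of height $u(x,t)$ there. For $j\neq n$, the functional
\begin{align*}
 Q(t)=\int_\R G_j\,\partial_xG_n\,dx
\end{align*}
therefore takes values in $[0,g(c_j)g(c_n)]$. If $[t_1,t_2]$ does not meet $\Gamma$, then an integration by parts (after mollification) shows that $Q(t_2)-Q(t_1)$ is the integral over $\R\times[t_1,t_2]$ of the Jacobian
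\begin{align}\label{eqnJac}
\begin{split}
 & \partial_tG_j\,\partial_xG_n-\partial_xG_j\,\partial_tG_n=DG_j\,\partial_xG_n-\partial_xG_j\,DG_n\\
 & \qquad=\frac{v_+^2A_+}{16}\bigl(c_n(x,t)-c_j(x,t)\bigr)w(c_j(x,t))\,w(c_n(x,t))\,\nu_j\nu_n.
\end{split}
\end{align}
Because the eigenvalues are ordered, this expression never changes sign.

We next show that $Q$ has a two-sided limit at each $t_0\in\Gamma$. For $t\notin\Gamma$, let $X(\,\cdot\,,t)$ be the inverse of the function
\begin{align*}
 x\mapsto\alpha=x+\int_{-\infty}^xv_+^2\,dy=x+\mu((-\infty,x),t)+u(x,t)^2.
\end{align*}
By (F1), these functions converge as $t\to t_0$ to a strictly increasing function, except possibly at the atoms of $\mu(\,\cdot\,,t_0)$. Their inverses have Lipschitz constant at most one and hence converge locally uniformly.

In the variable $\alpha$, the system $Y_x=UY$ has coefficients built linearly from $X_\alpha$, $v_+X_\alpha$ and $v_+^2X_\alpha$. These are bounded by one, and they are the $\alpha$-derivatives of
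\begin{align*}
 X, \qquad u(X,t)+\int_0^Xu(y,t)\,dy, \qquad \alpha-X,
\end{align*}
all of which converge locally uniformly. So the coefficients converge weak-$\ast$ in $L^\infty$. The initial values $(1,1-2zu(X,t))^\top$ at a fixed, sufficiently negative $\alpha$ converge as well. By Gronwall's inequality, the Arzel\`a--Ascoli theorem and uniqueness for the limiting linear system, $W(z,X(\alpha,t),t)$ converges locally uniformly in $\alpha$ for every $z$. As these are polynomials in $z$ of bounded degree, \eqref{eqnWG} shows that each $G_n(X(\alpha,t),t)$ converges locally uniformly too. Now $Q(t)$ is the Stieltjes integral $\int G_j\,dG_n$ of these continuous monotone functions over a fixed compact interval, and hence it converges as $t\to t_0$.

Thus $Q$ extends to a continuous monotone function on $\R$, and the integral over $\R^2$ of the modulus of \eqref{eqnJac} is at most $g(c_j)g(c_n)$. Summing over all $j\neq n$ gives the claim.
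\end{proof}

For suitable weights, the interaction controls the defect $\rho(\,\cdot\,,t)$ of $u(\,\cdot\,,t)$.

\begin{corollary}\label{corDefect}
Let $1\leq p\leq2$ and $\delta>0$. Then
\begin{align}
 \int_{\{t\,:\,\|\rho(\,\cdot\,,t)\|_\infty>2\delta\}}\|\rho(\,\cdot\,,t)\|_\infty^{2p+1}dt\lesssim\biggl(\sum_n\min\bigl(|c_n|^p,\delta^{p-2}c_n^2\bigr)\biggr)^2.
\end{align}
\end{corollary}

\begin{proof}
We choose $w(b)=\max(|b|,\delta)^{p-2}$, so that $g(b)\leq\min(|b|^p,\delta^{p-2}b^2)$. Fix $t\notin\Gamma$ and a point $x_0$ with $\rho(x_0)>2\delta$. Unless indicated otherwise, $a_\pm$, $A_\pm$ and $s$ are evaluated at $x_0$; note that $s>\delta$. For $x\in[x_0,x_0+1]$, write $K=K_{x,t}$, $\nu=\nu_{x,t}$ and
\begin{align*}
 d\tilde\nu(b)=\frac{d\nu(b)}{\chi(b)^2}, \qquad \chi(b)=\Bigl(1+\frac{b^2}{s^2}\Bigr)^{1/2}.
\end{align*}
Let $\gamma$ be the barycenter of $\tilde\nu$ and $\mathcal V=\int(b-\gamma)^2d\tilde\nu(b)$. Since $w\geq s^{p-2}/\chi$ and $|b-b'|\leq s\chi(b)\chi(b')$, the double integral in \eqref{eqnI} is at least
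\begin{align}\label{eqnVar}
 s^{2p-5}\iint(b-b')^2d\tilde\nu(b)\,d\tilde\nu(b')=2s^{2p-5}\,\tilde\nu(\R)\,\mathcal V.
\end{align}

We bound the last two factors from below by duality. If $f\in\cH$ vanishes on $(-\infty,x_0-1]$, then \eqref{eqnK} gives $\|Kf\|\lesssim s\|f\|$, because the truncation has norm $O(s)$ in $H^1(x_0-1,\infty)$. Hence $\|\chi(K)f\|\lesssim\|f\|$, and for every polynomial $\psi$,
\begin{align}\label{eqnDual}
 |\spr{\psi(K)k_x}{f}|\lesssim\|\psi\|_{L^2(\tilde\nu)}\|f\|.
\end{align}
Taking $\psi=1$ and $f$ with $f(x)=1$, $\|f\|\lesssim1$, we see that $\tilde\nu(\R)\gtrsim1$.

Next, the first identity in \eqref{eqnIds} shows that for all $f\in\cH$,
\begin{align}\label{eqnKk}
 \spr{(K-u(x))k_x}{f}=\frac12\int_{-\infty}^x\E^{(y-x)/2}v_-\Bigl(\frac f2-f'\Bigr)dy.
\end{align}
As $\|f/2-f'\|_{L^2}=\|f\|$, the measure $\nu$ has mean $u(x)$ and variance at most $A_-(x)/4$. Since $|u(x)|\lesssim s$ and $A_-(x)\leq A_-+2s^2$, it follows that
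\begin{align*}
 |u(x)-\gamma|^2=\biggl(\int(b-\gamma)\,d\nu(b)\biggr)^2\leq\mathcal V\int\chi^2d\nu\lesssim\mathcal V\,\frac{s^2+A_-}{s^2}.
\end{align*}
Let $f$ vanish on $(-\infty,x_0-1]$, solve $f/2-f'=v_-\mathbf 1_{(x_0-1,x_0)}$ up to $x$, and equal $f(x)k_x$ beyond $x$. Then $\|f\|\lesssim a_-$, and \eqref{eqnKk} is at least $a_-^2/(2\E)$. Using \eqref{eqnDual} with $\psi(b)=b-\gamma$ and the bound on $|u(x)-\gamma|$, we conclude that
\begin{align}\label{eqnVlow}
 \mathcal V\gtrsim\frac{s^2a_-^2}{s^2+A_-}.
\end{align}

It remains to integrate over $x$. The function $B(x)=\E^{x_0-x}A_+(x)$ satisfies $B\leq A_+(\,\cdot\,)$ and $-B'=\E^{x_0-x}v_+^2\leq v_+^2$ for $x\geq x_0$. Therefore
\begin{align*}
 \int_{x_0}^{x_0+1}v_+(x)^2A_+(x)\,dx\geq\frac{B(x_0)^2-B(x_0+1)^2}{2}\geq\frac{A_+a_+^2}{2\E}.
\end{align*}
Together with \eqref{eqnVar} and \eqref{eqnVlow}, this proves the first of the bounds
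\begin{align*}
 \mathcal I(t)\gtrsim s^{2p-3}a_-^2a_+^2\frac{A_+}{s^2+A_-}, \qquad \mathcal I^\ast(-t)\gtrsim s^{2p-3}a_-^2a_+^2\frac{A_-}{s^2+A_+}.
\end{align*}
In the second one, $\mathcal I^\ast$ is the interaction of the solution $u(-x,-t)$, which has the same spectrum, and the bound follows by symmetry.

With $M=\max(A_-,A_+)\geq(a_-^2+a_+^2)/(2\E)$, one of the two fractions is at least $M/(s^2+M)\gtrsim(a_-^2+a_+^2)/s^2$. Thus
\begin{align*}
 \mathcal I(t)+\mathcal I^\ast(-t)\gtrsim s^{2p-2}\rho(x_0)^3\gtrsim\rho(x_0)^{2p+1}.
\end{align*}
Now take the supremum over $x_0$ and apply Theorem~\ref{thmInt} to both solutions.
\end{proof}

\section{Applications to long-time asymptotics}

Let $u$ be the conservative solution of \eqref{eqnCH} with arbitrary initial data $u_0\in H^1(\R)$. We set $c=c(u_0)$, $\omega_0=u_0-u_0''$ and
\begin{align*}
 R(t)=R(u(\,\cdot\,,t),c), \quad t\in\R.
\end{align*}
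Since none of the constants above depends on the number of peaks, our main result follows by approximation.

\begin{theorem}\label{thmMain}
There is an absolute constant $C$ such that
\begin{align}\label{eqnMain}
 \int_\R R(t)^{2p+1}dt\leq C\biggl(\sum_n|c_n|^p\biggr)^2, \qquad 1\leq p\leq2.
\end{align}
In particular, one has
\begin{align}\label{eqnEnd}
 \int_\R R(t)^5dt\leq C\|u_0\|_{H^1}^4, \qquad \int_\R R(t)^3dt\leq C|\omega_0|(\R)^2,
\end{align}
the latter if $\omega_0$ is a finite signed measure. Moreover, $R(t)\to0$ as $t\to\pm\infty$.
\end{theorem}

\begin{proof}
Choose multi-peakon solutions $u^k$ whose initial data converge to $u_0$ in $H^1(\R)$, and denote the corresponding quantities by $c^k$, $R^k$ and $\rho^k$. The operators \eqref{eqnK} converge in norm, so that $c^k\to c$ uniformly, and hence also in $\ell^2$ by \eqref{eqnTrace}. For each $\delta>0$ this implies
\begin{align*}
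 \lim_{k\to\infty}\sum_n\min\bigl(|c^k_n|^p,\delta^{p-2}|c^k_n|^2\bigr)=\sum_n\min\bigl(|c_n|^p,\delta^{p-2}c_n^2\bigr)\leq\sum_n|c_n|^p.
\end{align*}
By (F2) and \eqref{eqnLip}, we have $R^k(t)\to R(t)$ for every $t$. By (F3) and Theorem~\ref{thmLocal}, there is an absolute constant $C_4$ with $R^k(t)\leq C_4\|\rho^k(\,\cdot\,,t)\|_\infty$ for all but finitely many $t$. Corollary~\ref{corDefect} and Fatou's lemma now give
\begin{align*}
 \int_{\{t\,:\,R(t)>2C_4\delta\}}R(t)^{2p+1}dt\lesssim\biggl(\sum_n|c_n|^p\biggr)^2.
\end{align*}
Letting $\delta\to0$ proves \eqref{eqnMain}, and \eqref{eqnEnd} follows from \eqref{eqnTrace}.

Finally, $u(\,\cdot\,,t)$ is bounded in $H^1(\R)$ and thus $u_t$ is bounded in $L^2(\R)$ by \eqref{eqnCH}. Hence $t\mapsto u(\,\cdot\,,t)$ is uniformly continuous in the supremum norm. So $R$ is uniformly continuous by \eqref{eqnLip}, and since $R^5$ is integrable, $R$ tends to zero.
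\end{proof}

By Chebyshev's inequality, the solution is $\varepsilon$-resolved outside of a set of times of measure at most
\begin{align}\label{eqnMeasure}
 C\,\varepsilon^{-2p-1}\biggl(\sum_n|c_n|^p\biggr)^2.
\end{align}
Equivalently, on any time interval of length $T$, and apart from an arbitrarily small fixed fraction of it, $R(t)$ is of order $T^{-1/5}$ for finite energy and of order $T^{-1/3}$ for finite momentum. Conservation of energy turns this into a bound in $H^1(\R)$.

\begin{corollary}\label{corH1}
If $\varepsilon>R(t)$ and $x_n$ are the points from Definition~\ref{defRes}, then
\begin{align}
 \biggl\|u(\,\cdot\,,t)-\sum_{|c_n|>\varepsilon}c_n\E^{-|\,\cdot\,-x_n|}\biggr\|_{H^1}^2\leq16\sum_n\min\bigl(c_n^2,\varepsilon|c_n|\bigr).
\end{align}
\end{corollary}

\begin{proof}
Denote the finite sum of peakons by $S$. The $H^1$ inner product of a function $f$ with $\E^{-|\,\cdot\,-y|}$ is $2f(y)$. Hence the left-hand side equals
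\begin{align*}
 \|u(\,\cdot\,,t)\|_{H^1}^2-4\sum_{|c_n|>\varepsilon}c_nu(x_n,t)+2\sum_{|c_n|>\varepsilon}c_nS(x_n).
\end{align*}
The first term is at most $2\sum_nc_n^2$ by (F1) and \eqref{eqnTrace}. It remains to insert $|u(x_n,t)-c_n|\leq3\varepsilon$ and $|S(x_n)-c_n|\leq2\varepsilon$ from Lemma~\ref{lemR}.
\end{proof}

When the phase shifts are known, the positions can be identified. In particular, the next result applies to conservative solutions in the setting of \cite[Theorem~4.1]{et16}.

\begin{corollary}
Suppose that $\omega_0$ is a finite signed measure and that \eqref{eqnET} holds in some sector around each of the rays $2\lambda x=t$. Then \eqref{eqnET} holds in $H^1(\R)$ and thus uniformly for all $x\in\R$.
\end{corollary}

\begin{proof}
Choose $\varepsilon(t)>R(t)$ with $\varepsilon(t)\to0$ and corresponding points $x_j(t)$. Fix $c_n=1/(2\lambda)$ and put $y(t)=c_nt-\xi_\lambda$. By assumption and dominated convergence, $u(y(t)+\,\cdot\,,t)\to c_n\E^{-|\,\cdot\,|}$ locally uniformly. For large $t$, Lemma~\ref{lemR} then provides an index $j=j(t)$ with $y(t)\in B_j$ and $c_j\E^{-|y(t)-x_j(t)|}\to c_n$. So $j(t)$ ranges over a finite set, $x_j(t)-y(t)$ stays bounded and the radius of $B_j$ tends to infinity. Using Lemma~\ref{lemR} again, we get
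\begin{align*}
 c_j\E^{-|\,\cdot\,+y(t)-x_j(t)|}\to c_n\E^{-|\,\cdot\,|}
\end{align*}
locally uniformly. As the eigenvalues are simple \cite{et13}, this forces $j(t)=n$ for large $t$ and $x_n(t)-y(t)\to0$.

Since $\sum_n|c_n|$ is finite, the difference between the sum of peakons in Corollary~\ref{corH1} and the series in \eqref{eqnET} tends to zero in $H^1(\R)$. The bound in that corollary tends to zero as well.
\end{proof}

We conclude by showing that Theorem~\ref{thmMain} is sharp. The extremal solutions consist of $N$ fast peakons which overtake $N$ slow ones, one pair at a time.

\begin{proposition}\label{propSharp}
There is an absolute constant $\kappa>0$ with the following property. For every $N\in\N$ and $\eta>0$ there is a solution with $2N$ positive peaks and $c_1,\ldots,c_{2N}\in[\eta,4\eta]$ such that $R(t)\geq\kappa\eta$ on a set of measure $2N^2/\eta$.
\end{proposition}

\begin{proof}
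Due to the scaling $u\mapsto\eta\,u(x,\eta t)$, we may take $\eta=1$. Fix distinct numbers $c_1,\ldots,c_N\in[3,4]$ and $c_{N+1},\ldots,c_{2N}\in[1,2]$. For arbitrary $\beta_i(t)=\beta_i(0)\E^{c_it}>0$ put
\begin{align*}
 \Delta_k^l=\sum_{|I|=k}\ \prod_{i\in I}\frac{\beta_i}{c_i^l}\prod_{i,i'\in I,\ i<i'}\Bigl(\frac{1}{c_i}-\frac{1}{c_{i'}}\Bigr)^2,
\end{align*}
where $I$ runs through subsets of $\{1,\ldots,2N\}$ and $\Delta_0^l=1$. According to \cite{bss} (see \cite{ls} for this form), the formulas
\begin{align}\label{eqnBSS}
 q_k=\ln\frac{\Delta_k^0}{\Delta_{k-1}^2}, \qquad m_k=\frac{\Delta_k^0\Delta_{k-1}^2}{\Delta_k^1\Delta_{k-1}^1}, \qquad k=1,\ldots,2N,
\end{align}
define a global multi-peakon solution with $q_1>\cdots>q_{2N}$, for which $K_u$ has the eigenvalues $c_i$. Choose real numbers $\vartheta_i$ such that the lines $\tau\mapsto\vartheta_i+c_i\tau$ cross pairwise at distinct times $\tau_{ij}$, and let $\beta_i(0)=\E^{T\vartheta_i}$ with a large parameter $T$.

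Fix $i\leq N<j$ and consider $t=T\tau_{ij}+t'$ with $t'$ bounded. Comparing exponents in \eqref{eqnBSS}, we see that the $m_k$ stay bounded as $T\to\infty$. We also see that $q_k$ equals, up to $O(1)$, the product of $T$ and the $k$-th largest value of our lines at time $\tau_{ij}$. Let $I_0$ index the lines whose value at this time exceeds that of lines $i$ and $j$, and let $k=|I_0|$. Then all other peaks recede from the peaks $k+1$ and $k+2$ as $T\to\infty$.

Moreover, the sums $\Delta^l_{k+r}$ with $r=0,1,2$ are dominated by the sets with $I_0\subseteq I\subseteq I_0\cup\{i,j\}$. This gives
\begin{align*}
 \Delta_{k+r}^l=\Delta_k^0\,\tilde\Delta_r^l\,(1+o(1))\prod_{n\in I_0}c_n^{-l}, \quad r=0,1,2,
\end{align*}
where $\tilde\Delta$ is formed from $c_i$, $c_j$ alone, with $\tilde\beta_i=\beta_i\prod_{n\in I_0}(c_i^{-1}-c_n^{-1})^2$ and likewise $\tilde\beta_j$. Here $\tilde\beta_i/\tilde\beta_j=\E^{(c_i-c_j)(t'-t_{ij})}$ with a number $t_{ij}$ independent of $T$. By \eqref{eqnBSS}, the function $u(q_{k+2}(t)+\,\cdot\,,t)$ therefore converges locally uniformly to a two-peakon profile which depends only on $c_i$, $c_j$ and $t'-t_{ij}$. The convergence is uniform for $|t'-t_{ij}|\leq1$.

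As these three parameters range over $[3,4]\times[1,2]\times[-1,1]$, the limits form a compact family which does not depend on $N$. Its members have two distinct corners in the interior of a fixed compact interval $E$, and their values at zero have a positive lower bound. The single peakons with heights in $[0,4]$ form a compact subset of $C(E)$ and have at most one corner. Hence the two families have a positive distance in $C(E)$.

Suppose that $T$ is large, $|t'-t_{ij}|\leq1$ and $u(\,\cdot\,,t)$ is $\varepsilon$-resolved with $\varepsilon$ below a small absolute constant $\kappa$. By Lemma~\ref{lemR}, the point $q_{k+2}(t)$ lies in some $B_n$, within a bounded distance of $x_n$. As $B_n$ has radius at least $\ln(1/\varepsilon)$, it contains $q_{k+2}(t)+E$. On this interval $u(\,\cdot\,,t)$ is then within $3\varepsilon$ of a single peakon, which is impossible for small $\kappa$. Thus $R\geq\kappa$ on the $N^2$ intervals $T\tau_{ij}+t_{ij}+[-1,1]$, and these are disjoint for large $T$.
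\end{proof}

For the solutions in Proposition~\ref{propSharp}, both sides of \eqref{eqnMain} are comparable to $N^2\eta^{2p}$, and the bound \eqref{eqnMeasure} is attained up to a constant for $\varepsilon=\kappa\eta/2$. Choosing $\eta=N^{-1/p}$ keeps $\sum_n|c_n|^p$ bounded, while
\begin{align*}
 \int_\R R(t)^rdt\geq2\kappa^r\eta^{\,r-2p-1}\to\infty, \qquad 0<r<2p+1,
\end{align*}
as $N\to\infty$. These solutions have positive momentum, so that $|\omega_0|(\R)=2\sum_nc_n$. Consequently, the exponents five and three in \eqref{eqnEnd} cannot be lowered, even if the right-hand sides are replaced by arbitrary increasing functions of the respective norms.

\end{document}
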